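\documentclass[11pt]{article}
\usepackage[hmargin=1.2in,vmargin=1.33in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\P}{\operatorname{\mathbf{P}}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\newcommand{\Var}{\operatorname{\mathbf{Var}}}
\newcommand{\Cov}{\operatorname{\mathbf{Cov}}}
\DeclareMathOperator{\Dist}{\mathbf{D}}
\DeclareMathOperator{\NONMANIP}{NONMANIP}
\DeclareMathOperator{\TRIV}{TRIV}
\DeclareMathOperator{\tp}{top}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The Geometry of Manipulation in Every Dimension --\\
a Quantitative Gibbard-Satterthwaite Theorem\\ Free of the Number of Alternatives}
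\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a social choice function with $n$ voters and $q\ge3$ alternatives that is $\eps$-far from every non-manipulable function. We prove that the number $s$ of voters who can manipulate a uniformly random profile satisfies $\E\sqrt s\ge c\eps^K$, where $c$ and $K$ are absolute constants. In particular, the profile is manipulable with probability at least $c\eps^K/\sqrt n$. This bound has the optimal dependence on $n$, has no dependence on $q$, and does not assume neutrality.

The same bound is attained by voters who evaluate $f$ only $\mathrm{poly}(n/\eps)$ times, however many alternatives there are. For functions far from dictators and from two-valued functions, the results extend to all Plackett-Luce distributions, with no dependence on the weights.

The proof combines an approximate form of Harris' inequality with a count of dimensions. When three bodies of outcomes meet with few manipulations, their sections form a one-parameter family, and only a single voter can move along such a family.
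\end{abstract}

\newpage

\section{Introduction}

An election rule asks every voter for a ranking of the alternatives and announces a winner. Its designer would like the voters to have no reason to lie. This has been known to be impossible since the 1970's. Much later work asks whether the opportunities to lie can at least be made rare, or hard to find.

\paragraph{Manipulations.} Let $L_q$ be the set of rankings of $[q]$. A \emph{social choice function} is a map $f\colon L_q^n\to[q]$.

\begin{definition}[Manipulation]
Profiles $x,y\in L_q^n$ form a \emph{manipulation pair} for voter $i$ if they differ only in coordinate $i$ and $x_i$ ranks $f(y)$ above $f(x)$. In that case voter $i$ \emph{can manipulate} at $x$. We write $s_f(x)$ for the number of voters who can manipulate at $x$, and call $f$ \emph{manipulable at} $x$ if $s_f(x)>0$.
\end{definition}

A \emph{dictator} is a function $x\mapsto\tp_H(x_i)$ that elects the favorite of a fixed voter $i$ in a fixed nonempty set $H\subseteq[q]$. A \emph{monotone duple} chooses between two fixed alternatives $a,b$ by a monotone function of the set of voters who prefer $a$ to $b$.

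\begin{theorem}[Gibbard-Satterthwaite \cite{Gib73,Sat75}]
The social choice functions that are manipulable at no profile are the dictators and the monotone duples.
\end{theorem}

\paragraph{Quantitative social choice.} A robust version of this theorem should say that a function far from these exceptions is manipulable often.

\begin{definition}[Distance]
For a random profile $X$ and a class $G$ of social choice functions, let $\Dist(f,G)=\min_{g\in G}\P(f(X)\ne g(X))$. Let $\NONMANIP$ be the class of dictators and monotone duples. Let $\TRIV$ be the larger class of dictators and functions that take at most two values.
\end{definition}

Isaksson, Kindler and Mossel \cite{IKM12} showed that a neutral function on $q\ge4$ alternatives that is $\eps$-far from depending on one voter is manipulable at a uniform profile with probability at least $10^{-4}\eps^2n^{-3}q^{-30}$. Mossel and R\'acz \cite{MR15} removed neutrality, with the bound $10^{-39}\eps^{15}n^{-67}q^{-166}$. These bounds leave room for a rule that becomes safe as the number of alternatives grows. That is the regime of interest for computational hardness, since with few alternatives a voter can try every ballot.

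\subsection{Our results}

We show that there is no such rule. Below, $c>0$ and $K$ denote absolute constants, which may differ between statements.

\begin{theorem}[main theorem]\label{thm:main}
Let $n\ge1$, $q\ge3$, and let $X\in L_q^n$ be uniform. If $\Dist(f,\NONMANIP)\ge\eps$, then
\begin{equation}\label{eq:main}
\E\sqrt{s_f(X)}\ \ge\ c\,\eps^K .
\end{equation}
Consequently
\[
\P(f\text{ is manipulable at }X)\ge\frac{c\,\eps^K}{\sqrt n}
\qquad\text{and}\qquad
\E s_f(X)\ge c^2\eps^{2K}.
\]
\end{theorem}

For fixed small $\eps$, both consequences have the correct order in $n$ and $q$ simultaneously. For the first, take plurality among three fixed alternatives. It is far from $\NONMANIP$ for large $n$, and it is manipulable only at near-ties, which have probability $O(1/\sqrt n)$. For the second, take the \emph{shortlist rule} $f_k$, where $2\le k\le q/2$: voter $1$ nominates her top $k$ alternatives and voter $2$ chooses among them. This rule is $1/2$-far from $\TRIV$, and only voter $1$ can ever manipulate it.

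The theorem is not special to the uniform distribution. In the \emph{Plackett-Luce} model \cite{Luc59,Pla75}, voter $i$ has a weight $w_{ia}>0$ for each alternative $a$. She builds her ranking from the top, choosing each next alternative with probability proportional to its weight. The voters are independent. Equal weights give the uniform distribution.

\begin{theorem}[non-uniform profiles]\label{thm:PL}
Let $X$ have a Plackett-Luce distribution with arbitrary weights $w_{ia}>0$. If $\Dist(f,\TRIV)\ge\eps$ under this distribution, then \eqref{eq:main} holds.
\end{theorem}

The weights may differ between voters, and their ratios may be arbitrarily large. Our third result is that the manipulations can be found.

\begin{theorem}[finding manipulations]\label{thm:find}
There is a randomized procedure by which a voter searches for a manipulation, given the profile, her weights, $\eps$, and black-box access to $f$. It evaluates $f$ at most $(2n/\eps)^{K}$ times. Under the hypotheses of Theorem~\ref{thm:main} or of Theorem~\ref{thm:PL}, the number $\tilde s$ of voters for whom it succeeds satisfies $\E\sqrt{\tilde s}\ge c\eps^K$.
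\end{theorem}

The number of evaluations does not depend on $q$. So for fixed $\eps$, however complicated the rule and however many the alternatives, some voter finds a manipulation on an $\Omega(1/\sqrt n)$ fraction of the profiles. Up to a constant factor, computational hardness protects no better than plurality does.

We also obtain a bound for the simplest attempt at manipulation, a fresh random ballot.

\begin{corollary}[manipulation pairs]\label{cor:pairs}
Under the hypotheses of Theorem~\ref{thm:main} or of Theorem~\ref{thm:PL}, obtain $Y$ from $X$ by resampling the ballot of a uniformly chosen voter. Then
\[
\P((X,Y)\text{ is a manipulation pair})\ge\frac{c\,\eps^K}{n^2q}.
\]
\end{corollary}

Here the factor $1/q$ is necessary. Under $f_2$, a fresh ballot helps voter $1$ only if it elects her favorite, which has probability $1/q$.

We have not optimized the exponent of $\eps$. The proof gives $K=4500$ in Theorems~\ref{thm:main} and~\ref{thm:PL}, which is far worse than the exponents of $\eps$ in \cite{IKM12,MR15}. Those papers also find manipulations that permute only four adjacent alternatives. No bound free of $q$ is possible for such local lies: under $f_{q/2}$ they exist with probability $O(1/q)$.

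\subsection{History and related work}

Bartholdi, Tovey and Trick \cite{BTT89} and Bartholdi and Orlin \cite{BO91} proposed computational hardness as a defense against manipulation. Their results concern the worst case. Friedgut, Kalai and Nisan \cite{FKN08} gave the first general average-case theorem, for neutral functions on three alternatives. The version with Keller \cite{FKKN11} drops neutrality and gives $\E s_f\ge c\eps^6$ for $q=3$. Dobzinski and Procaccia \cite{DP08} treated two voters under Pareto optimality, and Xia and Conitzer \cite{XC08} treated a class of anonymous rules with $q$ fixed.

The paper \cite{IKM12} ends with four problems. It asks for a polynomial bound for a resampled ballot, for tight bounds (in particular whether they must decay with $q$), for the removal of neutrality, and for non-uniform distributions. The third was solved in \cite{MR15}, which is the best published bound for general functions that we know of. Corollary~\ref{cor:pairs} solves the first. Theorem~\ref{thm:main} solves the second as far as $n$ and $q$ are concerned. Theorem~\ref{thm:PL} answers the fourth for the Plackett-Luce family.

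Inequality \eqref{eq:main} has the form of Talagrand's isoperimetric inequality \cite{Tal93}. For two-valued functions it is essentially the directed version of that inequality, due to Khot, Minzer and Safra \cite{KMS18} and sharpened by Pallavoor, Raskhodnikova and Waingarten \cite{PRW22}. We use their theorem for functions that are close to two-valued, and nowhere else.

Two further ideas are borrowed. Describing a voter by the set of outcomes she can reach goes back to Barber\`a and Peleg \cite{BP90}. Using Harris' inequality to derive independence of irrelevant alternatives is due to \cite{FKN08,FKKN11}, who then apply the quantitative Arrow theorems of \cite{Kal02,Mos12,Kel12}. We replace that last step by a direct argument.

\subsection{Techniques}

Canonical paths pay for every adjacent transposition, and a union bound pays for every pair of alternatives. We avoid both by splitting the alternatives into just three parts and treating each part as one object.

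\paragraph{Correlation.} Harris' inequality survives the failure of monotonicity at manipulation points, with an error controlled by $\E\sqrt s$. The proof is a stopping argument in the spirit of Stein's martingale inequality \cite{Ste70}. It follows that each part has a champion, and that the winning part beats the other two in pairwise contests. Moreover, whether a champion wins depends only on which alternatives each voter ranks above it.

\paragraph{Counting dimensions.} Fix the data of one part, and consider the event that this part wins. We call this event a \emph{section}. The pairwise contests have almost no cycles, and this forces the sections to be almost nested. So a typical section is $\eta$-close to about an $\eta$ fraction of the others. On the other hand, a section that depends on two voters determines the position of the champion in both their rankings. It can then be $\eta$-close to only about an $\eta^2$ fraction. Hence the sections depend on one voter, and we show that she is a dictator.

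\subsection{Organization of the paper}

Section~\ref{sec:setup} reduces Theorems~\ref{thm:main} and~\ref{thm:PL} to a statement about menus. That statement is proved in Sections~\ref{sec:corr} to~\ref{sec:dict}. Theorem~\ref{thm:find} and Corollary~\ref{cor:pairs} are proved in Section~\ref{sec:find}. Section~\ref{sec:open} lists open problems.

\section{Setup and notation}\label{sec:setup}

All constants in $O(\cdot)$ are absolute. The norm $\|\cdot\|$ is the $L^2$ norm.

\paragraph{Clocks.} Let $t=(t_{ia})_{i\in[n],a\in[q]}$ be independent exponential variables with rates $w_{ia}$. Voter $i$ ranks the alternatives in increasing order of her clocks, so a smaller clock is better. This generates the Plackett-Luce distribution. We write $t_i$ for row $i$, $t_{-i}$ for the other rows, and $t_S$ for the columns in $S\subseteq[q]$.

Put $w_i(H)=\sum_{a\in H}w_{ia}$. The minimum of row $i$ over $H$ is exponential with rate $w_i(H)$. It is independent of $\tp_H(t_i)$, which equals $a\in H$ with probability $w_{ia}/w_i(H)$.

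\paragraph{Menus.} Let $W=W(t)\in[q]$ be a measurable function, the \emph{winner}. A \emph{system of menus} gives each voter a nonempty set $H_i=H_i(t_{-i})\subseteq[q]$, depending measurably on the other rows. Define
\[
W_i=\tp_{H_i}(t_i),\qquad M_i=\{W\ne W_i\},\qquad s=\sum_{i=1}^n\one_{M_i},
\qquad \sigma=\E\sqrt s,\qquad \xi=\sigma^{1/4}.
\]
Note that $\P(M_i)\le\sigma$ for each $i$.

\begin{theorem}\label{thm:menus}
Let $0<\eps\le1$, and suppose that some system of menus has $\sigma\le c\eps^{4500}$. Then $W$ differs from a member of $\TRIV$ with probability less than $\eps$. If all weights are equal, that member can be taken in $\NONMANIP$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:PL}]
Let $W=f(X)$, and let $H_i$ be the set of outcomes that voter $i$ can obtain by changing her ballot. Since $W\in H_i$, the event $M_i$ says exactly that voter $i$ can manipulate. So $s=s_f(X)$, and Theorem~\ref{thm:menus} gives \eqref{eq:main}. The two consequences follow from $\sqrt s\le\sqrt n\,\one_{\{s>0\}}$ and Jensen's inequality.
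\end{proof}

\paragraph{Two standard tools.} Harris' inequality \cite{Har60} says that two bounded nondecreasing functions of independent real variables have nonnegative covariance. The Efron-Stein decomposition \cite[Chapter 8]{OD14} writes an $L^2$ function of independent variables as an orthogonal sum $h=\sum_Rh_R$ over sets $R$ of variables. Here $h_R$ depends only on the variables in $R$ and has mean zero in each of them.

\section{Correlation Despite Manipulation}\label{sec:corr}

The dependence on $n$ in all our results comes from the following lemma.

\begin{lemma}\label{lem:harris}
Let $Y=(Y_1,\dots,Y_n)$ have independent coordinates. Let $F,G,F_i,G_i$ be $[0,1]$-valued functions of $Y$, and let $M_i$ be events such that $F=F_i$ and $G=G_i$ outside $M_i$. Suppose that
\[
\Cov\big(F_i(Y_i,y_{-i}),\,G_i(Y_i,y'_{-i})\big)\ge0
\qquad\text{for all $i$ and all }y_{-i},y'_{-i}.
\]
Put $s=\sum_i\one_{M_i}$ and $\sigma=\E\sqrt s$. Then $\Cov(F,G)\ge-5\sqrt\sigma$.
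\end{lemma}

\begin{proof}
We may assume $\sigma\le1$. Let $\mathcal F_i$ be generated by $Y_1,\dots,Y_i$, and let $\Delta_iF=\E[F|\mathcal F_i]-\E[F|\mathcal F_{i-1}]$. Put $N_i=\E[\sqrt s\,|\mathcal F_i]$, and let $J$ be the first $i\ge0$ with $N_i>1$, or $\infty$ if there is none. Doob's inequality gives $\P(J\le n)\le\sigma$. Stopping the martingales of $F$ and $G$ at $J$, we get
\begin{equation}\label{eq:stop}
\Cov(F,G)\ge\sum_{i=1}^n\E\big[\one_{\{J\ge i\}}\Delta_iF\,\Delta_iG\big]-\sigma .
\end{equation}

Let $e_i=\E[F-F_i|\mathcal F_i]$. By Cauchy-Schwarz,
\[
e_i^2\le\P(M_i|\mathcal F_i)^2\le N_i\,\E[\one_{M_i}/\sqrt s\,|\mathcal F_i],
\]
where $0/0=0$. We use this bound when $J>i$, and $e_i^2\le1$ when $J=i$. This gives
\[
\sum_i\E\big[\one_{\{J\ge i\}}e_i^2\big]\le\P(J\le n)+\E\sum_i\one_{M_i}/\sqrt s\le2\sigma .
\]
Since $\{J\ge i\}\in\mathcal F_{i-1}$, the same bound holds for $d_i=e_i-\E[e_i|\mathcal F_{i-1}]$. It also holds for the analogous variables $d_i'$ defined from $G$.

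Now $\Delta_iF-d_i=\Delta_iF_i$ and $\Delta_iG-d_i'=\Delta_iG_i$. Averaging the hypothesis over two independent copies of $Y_{i+1},\dots,Y_n$ shows that $\E[\Delta_iF_i\,\Delta_iG_i|\mathcal F_{i-1}]\ge0$. So the sum in \eqref{eq:stop} is at least
\[
\sum_i\E\big[\one_{\{J\ge i\}}(d_i\,\Delta_iG+d_i'\,\Delta_iF-d_id_i')\big]\ge-\sqrt{2\sigma}-2\sigma ,
\]
by Cauchy-Schwarz and $\Var F,\Var G\le1/4$. Finally, $3\sigma+\sqrt{2\sigma}\le5\sqrt\sigma$.
\end{proof}

We always apply the lemma to the rows of $t$, conditioned on information that leaves them independent. Jensen's inequality then bounds the average conditional covariance below by $-5\sqrt\sigma$, with the unconditional $\sigma$.

\begin{lemma}[champions]\label{lem:champ}
For every nonempty $S\subseteq[q]$ there is a function $W^S=W^S(t_S)\in S$ such that $\P(W\in S,\ W\ne W^S)\le5\xi$.
\end{lemma}

\begin{proof}
Condition on $t_S$, and split $S$ into two sets $S_1,S_2$. Take $F=\one_{\{W\in S_1\}}$ and $G=\one_{\{W\in S_2\}}$, and define $F_i,G_i$ in the same way from $W_i$. For any menu, $F_i$ and $G_i$ are nondecreasing in the clocks of row $i$ outside $S$. By Harris' inequality, Lemma~\ref{lem:harris} applies. Since $FG=0$,
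\[
\E\big[\P(W\in S_1|t_S)\P(W\in S_2|t_S)\big]\le5\sqrt\sigma .
\]
Put $p_a=\P(W=a|t_S)$ and $p=\sum_{a\in S}p_a$. Averaging over a uniformly random split gives $\E[p^2-\sum_{a\in S}p_a^2]\le20\sqrt\sigma$. Let $W^S$ maximize $p_a$ over $a\in S$. Then $p^2-\sum_{a\in S}p_a^2\ge(p-p_{W^S})^2$, so $\E[p-p_{W^S}]\le\sqrt{20}\,\xi$.
\end{proof}

Let $\tau(t_S)\in(0,\infty)^n$ be the column of the champion $W^S$. Let $\mathcal G_S$ be generated by $t_S$ and the bits $\one\{t_{ib}<\tau_i(t_S)\}$ for $i\in[n]$ and $b\notin S$.

\begin{lemma}[locality]\label{lem:local}
$\E\Var\big(\one_{\{W=W^S\}}\,\big|\,\mathcal G_S\big)\le5\sqrt\sigma$.
\end{lemma}

\begin{proof}
Given $\mathcal G_S$, the rows are independent. For any menu, $F_i=\one_{\{W_i=W^S\}}$ is then constant as a function of row $i$. Apply Lemma~\ref{lem:harris} with $F=\one_{\{W=W^S\}}$, $G=1-F$ and $G_i=1-F_i$.
\end{proof}

\subsection{Two outcomes}

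This subsection is needed only to pass from $\TRIV$ to $\NONMANIP$. We use the robust directed Talagrand inequality.

\begin{theorem}[\cite{KMS18,PRW22}; see also \cite{BKR23}]\label{thm:KMS}
Let $F\colon\{0,1\}^n\to\{0,1\}$. Assign each edge of the cube along which $F$ decreases to one of its endpoints, and let $\deg(x)$ be the number of edges assigned to $x$. Under the uniform measure, $F$ is within distance $O(\E\sqrt{\deg})$ of a monotone Boolean function.
\end{theorem}

\begin{proposition}\label{prop:two}
Suppose that all weights are equal and $\P(W\notin\{a,b\})\le\eps$. Then $W$ is within distance $2\eps+O(\xi)$ of a monotone duple.
\end{proposition}

\begin{proof}
Condition on the bits $x_i=\one\{t_{ia}<t_{ib}\}$. Take $F=\one_{\{W=a\}}$ and $G=\one_{\{W=b\}}$, and define $F_i,G_i$ from $W_i$. Given $x_i$, the variables $\min(t_{ia},t_{ib})$ and $|t_{ia}-t_{ib}|$ are independent. For any menu, $F_i$ and $G_i$ are nonincreasing in these two variables and nondecreasing in the other clocks of the row. So Lemma~\ref{lem:harris} gives $\E[\P(W=a|x)\P(W=b|x)]\le5\sqrt\sigma$. Let $\Gamma(x)\in\{a,b\}$ be the conditionally more likely of the two. Then $\P(W\ne\Gamma(x))\le\eps+O(\xi)$.

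Let $\omega$ consist of the unordered pairs $\{t_{ia},t_{ib}\}$ and all other clocks. It is independent of $x$, which is uniform. For fixed $\omega$, the function $F_i$ is nondecreasing in $x_i$. Hence every edge in direction $i$ along which $F$ decreases has an endpoint in $M_i$. Assign the edge to such an endpoint, so that $\deg\le s$.

By Theorem~\ref{thm:KMS}, $F(\omega,\cdot)$ is within distance $O(\E[\sqrt s\,|\omega])$ of a monotone function. Averaging over $\omega$, some monotone function is within distance $\eps+O(\xi)$ of $\one_{\{\Gamma=a\}}$.
\end{proof}

\section{Thresholds}\label{sec:thresholds}

Let $\tau^*=(t_{1W},\dots,t_{nW})$ be the column of the winner. We show that it is spread out on a logarithmic scale, and then that a fixed function can be described by comparisons with $\tau^*$ only rarely.

\begin{lemma}\label{lem:spread}
Let $i\ne j$ and $\kappa\le1$. Let $I,I'\subset(0,\infty)$ be intervals of measure at most $\kappa$ under $dv/v$. Then
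\[
\P(\tau^*_i\in I)\le\kappa+\sigma
\qquad\text{and}\qquad
\P(\tau_i^*\in I,\ \tau_j^*\in I')\le\kappa^2+3\sigma .
\]
\end{lemma}

\begin{proof}
Given all entries except $t_{ia}$, the event $\{W_i=a\}$ has the form $\{t_{ia}<m\}$ with $m\in[0,\infty]$. The density $\varphi$ of $t_{ia}$ is decreasing, so $v\varphi(v)\le\P(t_{ia}<m)$ for $v<m$. Therefore
\[
\P(W_i=a,\ t_{ia}\in I,\ E)\le\kappa\P(W_i=a,\ E)
\]
for every event $E$ that does not depend on $t_{ia}$. Summing over $a$ with $E$ the sure event gives the first bound, because $\P(W\ne W_i)\le\sigma$. Summing with $E=\{t_{ja}\in I'\}$ bounds the second probability by $\sigma+\kappa\P(t_{jW_i}\in I')\le\sigma+\kappa(\kappa+2\sigma)$.
\end{proof}

Fix $D\subseteq[q]$, and let $h$ be a function of $t_D$. For $\tau\in(0,\infty)^n$, let $\Pi_\tau h$ be the conditional expectation of $h$ given the bits $\one\{t_{ib}<\tau_i\}$, $i\in[n]$, $b\in D$. Write $h^{(i)}$ for the conditional expectation of $h$ given row $i$. Then
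\[
\Delta(h)=\min_i\|h-h^{(i)}\|^2
\]
measures how far $h$ is from depending on one voter.

\begin{lemma}\label{lem:dim}
For every fixed $h\in L^2$ and $\eta>0$, the set $\mathcal T=\{\tau:\|h-\Pi_\tau h\|^2\le\eta\}$ satisfies
\[
\P(\tau^*\in\mathcal T)=O\left(\min\left\{\frac{\eta}{\Var h},\ \frac{\eta^2}{\Delta(h)^2}\right\}+\sigma\right).
\]
\end{lemma}

\begin{proof}
Assume that $\mathcal T$ is nonempty, and fix $\tau'\in\mathcal T$. Decompose $h=\sum_Rh_R$ over sets of entries $R\subseteq[n]\times D$. Give each nonempty $R$ the mass $\|h_R\|^2$. The total mass is $V=\Var h$.

On the component indexed by $R$, the operator $\Pi_\tau$ is the projection onto a single unit vector $\chi^\tau_R$, the product of the standardized bits in $R$. For an exponential clock of rate $w$ and thresholds $v\le v'$, the two bits have correlation
\[
\sqrt{\frac{e^{wv}-1}{e^{wv'}-1}}\le\sqrt{\frac v{v'}} .
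\]
Let $\kappa\le1/2$. Call $R$ \emph{near} for $\tau$ if $|\log\tau_i-\log\tau_i'|\le\kappa$ for every row $i$ that meets $R$, and \emph{far} otherwise. If $R$ is far, then $0\le\langle\chi_R^\tau,\chi_R^{\tau'}\rangle\le e^{-\kappa/2}\le1-\kappa/3$. For unit vectors $\chi,\chi'$ we have $\langle g,\chi\rangle^2+\langle g,\chi'\rangle^2\le(1+|\langle\chi,\chi'\rangle|)\|g\|^2$. So for far $R$,
\[
\|h_R-\Pi_\tau h_R\|^2+\|h_R-\Pi_{\tau'}h_R\|^2\ge\frac\kappa3\|h_R\|^2 .
\]
Hence for $\tau\in\mathcal T$, the far sets have total mass at most $6\eta/\kappa$. In the two choices of $\kappa$ below we may assume $\kappa\le1/2$, since otherwise the corresponding bound is trivial.

First take $\kappa=12\eta/V$. If $\tau^*\in\mathcal T$, at least half of the mass is near for $\tau^*$. By Lemma~\ref{lem:spread}, each nonempty $R$ is near with probability at most $2\kappa+\sigma$. Markov's inequality gives the first bound.

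Next take $\kappa=24\eta/\Delta(h)$. Consider the ordered pairs $(R,R')$ of nonempty sets whose union meets at least two rows, with the product mass. Their total mass is at least $V\Delta(h)$: given $R$, pick a row that meets it, and then every $R'$ not contained in that row qualifies. If $\tau^*\in\mathcal T$, the pairs with a far member have mass at most $12V\eta/\kappa=V\Delta(h)/2$. So the pairs with both members near carry at least half of the total. By Lemma~\ref{lem:spread}, a given pair has both members near with probability at most $4\kappa^2+3\sigma$. Markov's inequality gives the second bound.
\end{proof}

\section{Three Bodies}\label{sec:three}

In this section and the next, $[q]$ is partitioned into three parts $A,B,C$, each of which contains $W$ with probability at least $\eps$. We set
\begin{equation}\label{eq:zeta}
\zeta=c_0\eps^{22}\qquad\text{and assume}\qquad \xi\le\zeta^{51}.
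\end{equation}
Here $c_0$ is a sufficiently small absolute constant, on which the constants in $O(\cdot)$ do not depend.

Write $U=t_A$, $V=t_B$ and $Z=t_C$ for the three independent blocks of columns. Say that $U$ \emph{beats} $V$, written $U\succ V$, if $W^{A\cup B}\in A$, and otherwise write $V\succ U$. This relation depends only on $U$ and $V$. Define it in the same way for the other two pairs of parts.

Call $t$ \emph{regular} if $W=W^S$ whenever $S$ contains $W$ and is a part or a union of two parts. By Lemma~\ref{lem:champ}, $t$ is regular except with probability $O(\xi)$. At a regular $t$, the block containing the winner beats both others. In particular,
\begin{equation}\label{eq:cycle}
\P(U,V,Z\text{ form a cycle under }\succ)=O(\xi).
\end{equation}

We single out $C$ as the \emph{center}. Everything below holds equally for the other two choices of center. For a value $z$ of $Z$, define
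\[
g_z^A(U)=\one_{\{z\succ U\}},\qquad g_z^B(V)=\one_{\{z\succ V\}},\qquad h_z=g_z^Ag_z^B,
\qquad\alpha_z=\E g_z^A,\qquad\beta_z=\E g_z^B .
\]
We call $h_z$ the \emph{section} at $z$. At a regular $t$, we have $h_Z(U,V)=\one_{\{W\in C\}}=\one_{\{W=W^C\}}$. So Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:local}
\E\|h_Z-\Pi_{\tau(Z)}h_Z\|^2=O(\xi),
\end{equation}
where the norm is taken over $(U,V)$ and $\Pi_\tau$ refers to $D=A\cup B$.

\begin{proposition}\label{prop:label}
There is a voter $i=i_C$ such that, outside a set of $z$ of probability $O(\zeta)$,
\begin{align*}
\alpha_z\in[\zeta,1-\zeta]&\ \Longrightarrow\ \|g_z^B-(g_z^B)^{(i)}\|^2\le\zeta,\\
\beta_z\in[\zeta,1-\zeta]&\ \Longrightarrow\ \|g_z^A-(g_z^A)^{(i)}\|^2\le\zeta .
\end{align*}
\end{proposition}

\begin{proof}
A Boolean function whose mean is outside $[\zeta,1-\zeta]$ has variance at most $\zeta$. So we need only consider those $z$ with both $\alpha_z$ and $\beta_z$ in $[\zeta,1-\zeta]$. Put $\eta=\zeta^{12}$ and $\theta=\zeta^{17}$, so that $\xi\le\theta^3$. By \eqref{eq:local}, after discarding probability $O(\zeta)$ we may work on the set
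\[
\mathcal Z=\{z:\ \alpha_z,\beta_z\in[\zeta,1-\zeta],\ \ \|h_z-\Pi_{\tau(z)}h_z\|^2\le\theta\zeta^2\}.
\]
Averaging over $V$ is a contraction, and it maps $h_z-\Pi_\tau h_z$ to $\beta_z(g^A_z-\Pi_\tau g_z^A)$. Hence $\|g^A_z-\Pi_{\tau(z)}g_z^A\|^2\le\theta$ on $\mathcal Z$, and similarly for $g_z^B$.

On $\mathcal Z$ we have $\E h_z\ge\zeta^2$. At a regular $t$ with $h_Z(U,V)=1$ we have $\tau(Z)=\tau^*$. So for every fixed set $\mathcal T$,
\begin{equation}\label{eq:transfer}
\P(Z\in\mathcal Z,\ \tau(Z)\in\mathcal T)\le\zeta^{-2}\big(\P(\tau^*\in\mathcal T)+O(\xi)\big).
\end{equation}
Let $Z'$ be an independent copy of $Z$. Below, probabilities of pairs refer to $(Z,Z')$.

\medskip\noindent\emph{Step 1: the factors of two sections are rarely close.}
Fix $z'\in\mathcal Z$. If $z\in\mathcal Z$ and $\|g_z^A-g_{z'}^A\|_1\le2\theta$, then
\[
\|g^A_{z'}-\Pi_{\tau(z)}g_{z'}^A\|^2\le(\sqrt{2\theta}+\sqrt\theta)^2\le6\theta .
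\]
Also $\Var g^A_{z'}\ge\zeta/2$. By the first bound of Lemma~\ref{lem:dim} and \eqref{eq:transfer}, such $z$ have probability $O(\theta/\zeta^3)=O(\zeta^{14})$. The same holds with $B$ in place of $A$.

\medskip\noindent\emph{Step 2: the sections are nested.}
Write $d_A(z,z')=\E[g_z^A(1-g_{z'}^A)]$, and define $d_B$ similarly. Then
\[
\E\big[d_A(Z,Z')\,d_B(Z',Z)\big]=\P(Z\succ U\succ Z'\succ V\succ Z).
\]
On this event there is a cycle on $(U,V,Z)$ if $U\succ V$, and a cycle on $(U,V,Z')$ otherwise. So by \eqref{eq:cycle} its probability is $O(\xi)$. By Markov's inequality and Step 1, all pairs in $\mathcal Z^2$ outside a set of probability $O(\zeta^{14})$ satisfy
\begin{gather*}
d_A(z,z')d_B(z',z)<\theta^2,\qquad d_A(z',z)d_B(z,z')<\theta^2,\\
d_A(z,z')+d_A(z',z)>2\theta,\qquad d_B(z,z')+d_B(z',z)>2\theta .
\end{gather*}
For such a pair we may assume by symmetry that $d_A(z,z')>\theta$. It follows in turn that $d_B(z',z)<\theta$, that $d_B(z,z')>\theta$, and that $d_A(z',z)<\theta$. Therefore
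\begin{equation}\label{eq:nested}
\E[h_{z'}(1-h_z)]\le2\theta .
\end{equation}
Call a pair \emph{nested} if \eqref{eq:nested} holds in one of the two orders. The non-nested pairs in $\mathcal Z^2$ have probability $O(\zeta^{14})$.

\medskip\noindent\emph{Step 3: a section depends on one voter.}
Let $\mathcal Z_1=\{z\in\mathcal Z:\Delta(h_z)>\zeta^4\}$ and $r=\P(Z\in\mathcal Z_1)$. Divide $[0,1]$ into $\lceil1/\eta\rceil$ equal intervals. By Cauchy-Schwarz, the pairs in $\mathcal Z_1^2$ with $\E h_z$ and $\E h_{z'}$ in the same interval have probability at least $\eta r^2/2$.

If such a pair is nested, then $\|h_z-h_{z'}\|_1\le\eta+4\theta\le5\eta$, and so $\|h_{z'}-\Pi_{\tau(z)}h_{z'}\|^2\le12\eta$. Fix $z'\in\mathcal Z_1$. By the second bound of Lemma~\ref{lem:dim} and \eqref{eq:transfer}, these $z$ have probability $O(\eta^2\zeta^{-10})=O(\zeta^{14})$. Adding the non-nested pairs, we get $\eta r^2=O(\zeta^{14})$. Thus $r=O(\zeta)$.

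\medskip\noindent\emph{Step 4: the voter is always the same.}
For $z\in\mathcal Z\setminus\mathcal Z_1$, choose a voter $i(z)$ with $\|h_z-h_z^{(i(z))}\|^2\le\zeta^4$. Since $h_z$ is Boolean, the corresponding $L^1$ distance is at most $2\zeta^4$. Functions of different rows are independent. So if $i(z)\ne i(z')$, then in both orders
\[
\E[h_{z'}(1-h_z)]\ge(\E h_{z'})(1-\E h_z)-4\zeta^4\ge\zeta^3-4\zeta^4>2\theta .
\]
Such pairs are not nested, so they have probability $O(\zeta^{14})$. Hence $i(z)$ takes a single value $i$ on $\mathcal Z\setminus\mathcal Z_1$, outside a set of probability $O(\zeta^7)$.

For the remaining $z$, averaging over $U$ gives
\[
\alpha_z^2\,\|g^B_z-(g_z^B)^{(i)}\|^2\le\|h_z-h_z^{(i)}\|^2\le\zeta^4 ,
\]
and the same argument applies to $g_z^A$. This proves the proposition.
\end{proof}

\section{From a Pivotal Voter to a Dictator}\label{sec:dict}

Proposition~\ref{prop:label} has content only when $\alpha_z$ or $\beta_z$ is away from $0$ and $1$. We first find a center for which both are. Put $\gamma=\eps/48$.

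\begin{lemma}\label{lem:center}
For some choice of center, $\P(\alpha_Z,\beta_Z\in[\gamma,1-\gamma])\ge\eps/4$.
\end{lemma}

\begin{proof}
For each center, $\E[\alpha_Z\beta_Z]\ge\eps-O(\xi)\ge3\eps/4$. So $\alpha_Z\beta_Z\ge\eps/4$ with probability at least $\eps/2$.

Suppose that the lemma fails. Then each part has a set of block values, of probability at least $\eps/8$, each of which beats the block of one specified other part with probability more than $1-\gamma$. Draw an arrow from each part to that other part. The arrows contain a cycle of length two or three.

Sample the blocks on this cycle independently, conditioned to lie in their sets. Along each arrow, the first block fails to beat the second with probability at most $8\gamma/\eps=1/6$. So with probability at least $1/2$ there is no failure. This is impossible for a cycle of length two. For a cycle of length three, it makes the probability in \eqref{eq:cycle} at least $(\eps/8)^3/2$, contrary to \eqref{eq:zeta}.
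\end{proof}

Let $i$ be the voter that Proposition~\ref{prop:label} assigns to this center. From now on, write $y=t_{-i}$ and $H(y)=H_i(y)$. For each part $S$, put
\[
p_S(y)=\P(W_i\in S\,|\,y)=\frac{w_i(H(y)\cap S)}{w_i(H(y))} .
\]
Say that $y$ is \emph{$\nu$-balanced} if $p_A(y),p_B(y),p_C(y)\ge\nu$. Set $\nu=\eps\gamma^2/384$, which is of order $\eps^3$.

\begin{lemma}\label{lem:balanced}
With probability at least $\eps/16$, $y$ is $\nu$-balanced.
\end{lemma}

\begin{proof}
Let $C$ be the center from Lemma~\ref{lem:center}. Put $\alpha'=\P(Z\succ U|y,Z)$ and $\beta'=\P(Z\succ V|y,Z)$. Averaging over row $i$ maps $(g_z^A)^{(i)}$ to the constant $\alpha_z$. So for every $z$ with $\alpha_z,\beta_z\in[\gamma,1-\gamma]$ outside the exceptional set of Proposition~\ref{prop:label}, we have $\E[(\alpha'-\alpha_z)^2|Z=z]\le\zeta$. The same holds for $\beta'$.

Let $p'_S=\P(W_i\in S|y,Z)$. Let $e$ be the conditional probability, given $(y,Z)$, that $t$ is irregular or $W\ne W_i$. Then $\E e=O(\xi)$. The blocks $U$ and $V$ are independent given $(y,Z)$, so
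\[
p'_C\ge\alpha'\beta'-e,\qquad p_A'\ge(1-\alpha')\beta'-e,\qquad p'_B\ge\alpha'(1-\beta')-e .
\]
With probability at least $\eps/4-O(\zeta/\gamma^2)\ge\eps/8$, both $\alpha'$ and $\beta'$ lie in $[\gamma/2,1-\gamma/2]$ and $e\le\gamma^2/8$. In that case all three $p'_S$ are at least $\gamma^2/8$.

Finally, $\E[p'_S|y]=p_S(y)$. So for each part $S$, we have $\P(p'_S\ge\gamma^2/8,\ p_S<\nu)\le8\nu/\gamma^2=\eps/48$.
\end{proof}

\begin{lemma}\label{lem:same}
Proposition~\ref{prop:label} assigns the voter $i$ to all three centers.
\end{lemma}

\begin{proof}
Let $C$ now be any center. Obtain $U'$ and $V'$ from $U$ and $V$ by resampling row $i$. Consider the event $E$ that
\[
W_i(U,V,Z)\in C,\qquad W_i(U',V,Z)\in A,\qquad W_i(U,V',Z)\in B .
\]
Given $y$, it is determined by the old clocks of voter $i$ on $H(y)$ and her new clocks on $H(y)\cap(A\cup B)$. It occurs if all of the following hold:
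\begin{itemize}
\item the smallest of these clocks is a new clock in $A$;
\item leaving out the new clocks in $A$, the smallest is a new clock in $B$;
\item the smallest old clock is in $C$.
\end{itemize}
By the lack of memory of exponential clocks, this has probability at least $(p_A/2)(p_B/2)p_C$. So $\P(E)\ge\eps\nu^3/64$, which is of order $\eps^{10}$.

On $E$, except with probability $O(\xi)$, we have both $g_Z^A(U)\ne g_Z^A(U')$ and $g_Z^B(V)\ne g_Z^B(V')$. Suppose that $i_C\ne i$. If $\alpha_z\notin[\zeta,1-\zeta]$, the first inequality has conditional probability $O(\zeta)$. For all other non-exceptional $z$, the function $g_z^B$ is close to a function of row $i_C$, so the second inequality has conditional probability $O(\zeta)$. Thus $\P(E)=O(\zeta)$, contrary to \eqref{eq:zeta}.
\end{proof}

It remains to show that the menu of voter $i$ is nearly constant. We measure the distance between menus by the pseudometric
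\[
d(y,y')=\P\big(\tp_{H(y)}(t_i)\ne\tp_{H(y')}(t_i)\big),
\]
where the probability is over $t_i$. Clearly $|p_S(y)-p_S(y')|\le d(y,y')$ for each part $S$. Let $\mathcal B$ be the set of $(\nu/2)$-balanced $y$.

\begin{lemma}\label{lem:invariant}
Obtain $y'$ from $y$ by resampling the columns of one part. Then
\[
\E[\one_{\{y\in\mathcal B\}}\,d(y,y')]=O(\sqrt\zeta/\nu^2).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:same} the three parts play symmetric roles. So assume that $B$ is resampled, and use the center $C$. Let $e(y,y')$ be the probability, over $t_i$, that exactly one of $\tp_{H(y)}(t_i)$ and $\tp_{H(y')}(t_i)$ lies in $C$.

We claim that $e(y,y')\ge(\nu/4)\,d(y,y')$ for $y\in\mathcal B$. If $p_C(y')\notin[\nu/4,1-\nu/4]$, then $e\ge|p_C(y)-p_C(y')|\ge\nu/4$. Otherwise, condition on the top element of $H(y)\cup H(y')$. The two tops differ exactly when this element lies in just one of the menus. In that case the top of the other menu keeps its unconditional distribution. It therefore falls on either side of $C$ with probability at least $\nu/4$. This proves the claim.

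Let $V'$ be the resampled block, in which row $i$ is unchanged. Up to an error $O(\xi)$, the quantity $\E[\one_{\{y\in\mathcal B\}}e(y,y')]$ is at most
\[
\P\big(y\in\mathcal B,\ \ Z\succ U,\ \ g_Z^B(V)\ne g_Z^B(V')\big).
\]
The contribution of $\alpha_Z<\zeta$ is at most $\zeta$. The contribution of $\alpha_Z\in[\zeta,1-\zeta]$ is $O(\zeta)$, by Proposition~\ref{prop:label}. So it suffices to show that the event $E=\{y\in\mathcal B,\ \alpha_Z>1-\zeta\}$ has probability $r=O(\sqrt\zeta/\nu)$.

On one hand,
\[
\P(E,\ W_i\in A)\le\P(\alpha_Z>1-\zeta,\ U\succ Z)+O(\xi)=O(\zeta).
\]
On the other hand, fix $y\in\mathcal B$. Let $k_S=w_i(H(y)\cap S)$, and let $m$ be the smallest clock of voter $i$ on $H(y)\cap C$. Then $Q=e^{-k_Cm}$ is uniform on $[0,1]$, and
\[
\P(W_i\in A\,|\,y,Z)=\frac{k_A}{k_A+k_B}\Big(1-Q^{(k_A+k_B)/k_C}\Big)\ge\frac\nu2\big(1-Q^{\nu/2}\big)\ge\frac{\nu^2}4(1-Q).
\]
The event $E$ is determined by $(y,Z)$, and $\E[\one_E(1-Q)]\ge r^2/2$. Hence $\nu^2r^2/8=O(\zeta)$, as required.
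\end{proof}

\begin{proposition}\label{prop:dict}
Under the assumptions of Section~\ref{sec:three}, $W$ is within distance $\eps$ of a dictator.
\end{proposition}

\begin{proof}
Starting from $y^0=y$, resample the three parts in turn to obtain $y^1,y^2,y^3$. Then $y^3$ is independent of $y^0$. Put $d_j=d(y^{j-1},y^j)$. Suppose that $y^0$ is $\nu$-balanced. Then either $y^0,y^1,y^2$ all lie in $\mathcal B$, or there is a $j$ with $y^{j-1}\in\mathcal B$ and $d_j>\nu/4$. In both cases
\[
d(y^0,y^3)\le\frac4\nu\sum_{j=1}^3\one_{\{y^{j-1}\in\mathcal B\}}\,d_j .
\]
By Lemmas~\ref{lem:invariant} and~\ref{lem:balanced}, there is a fixed value $y^*$ with
\[
\E d(y^*,y)=O\big(\sqrt\zeta/(\nu^3\eps)\big)=O(\sqrt{c_0}\,\eps).
\]
So $\P(W\ne\tp_{H(y^*)}(t_i))\le\sigma+O(\sqrt{c_0}\,\eps)\le\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:menus}}

If $\P(W\notin\{a,b\})\le\eps/4$ for some $a\ne b$, then $W$ is within distance $\eps/4$ of a two-valued function. With equal weights, Proposition~\ref{prop:two} gives a monotone duple within distance $\eps/2+O(\xi)<\eps$.

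Otherwise, list the alternatives in decreasing order of their probability of winning. Let $A$ be the shortest initial segment of probability at least $\eps/16$. Let $B$ be the shortest following segment with the same property, and let $C$ be the rest. Each of $A$ and $B$ is a singleton or has probability less than $\eps/8$, and $B$ can be a singleton only if $A$ is. Since no two alternatives carry probability $1-\eps/4$, the segment $B$ exists and $C$ has probability at least $\eps/8$.

Now apply Proposition~\ref{prop:dict} with $\eps/16$ in place of $\eps$. Condition \eqref{eq:zeta} reads $\sigma\le\big(c_0(\eps/16)^{22}\big)^{204}$, which holds when $c$ is small enough. \qed

\section{Finding Manipulations}\label{sec:find}

Theorem~\ref{thm:menus} allows arbitrary menus. We apply it to menus whose members a voter can obtain by a short search.

\begin{proof}[Proof of Corollary~\ref{cor:pairs}]
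Give each voter $m$ independent random ballots, and let $H_i$ be the set of outcomes that they produce against $X_{-i}$. Write $\sigma_0=c\eps^{4500}$. Theorem~\ref{thm:menus} applies for every fixed choice of these ballots, so $\E s\ge\sigma_0^2$.

If $W\ne W_i$, then either $W\notin H_i$ or one of the $m$ ballots is a manipulation. Let $\mu_a=\P(W=a|X_{-i})$. The first event has conditional probability $\sum_a\mu_a(1-\mu_a)^m\le q/m$. So if $\pi$ is the probability in the corollary, then $\sigma_0^2\le nq/m+nm\pi$. Take $m=\lceil2nq/\sigma_0^2\rceil$.
\end{proof}

To remove the dependence on $q$, the lie must be correlated with the truth. Fix a voter and the other ballots, and drop the index $i$. The voter faces a function $g(t)$ of her own clocks $t=(t_a)_{a\in[q]}$, which she samples from their conditional distribution given her ranking.

\begin{definition}[The search]
Let $0<\eta<1/4$ and $\rho=\eta^{16}$. The search has $\lceil\eta^{-2}\rceil$ rounds. In each round, the voter draws fresh clocks $t''$ and sets
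\[
\theta_0=t''_{g(t'')},\qquad\theta=\theta_0/\eta^2 .
\]
She then tries $\lceil\eta^{-25}\rceil$ independent lies $t'$, generated as follows. Independently for each $b$, with probability $\rho$ she draws $t'_b$ conditioned to be on the same side of $\theta$ as $t_b$. Otherwise she draws $t'_b$ afresh. The search succeeds if she prefers some $g(t')$ to $g(t)$.
\end{definition}

The search evaluates $g$ at most $O(\eta^{-27})$ times. Each clock $t'_b$ is generated from $t_b$ and $\theta$ alone, so it need only be generated when $g$ inspects $b$. Call a round \emph{good} if $\P(t_{g(t)}\le\theta_0)\in[\eta,2\eta]$ for its value of $\theta_0$. The variable $t_{g(t)}$ has a continuous distribution, so a round is good with probability $\eta$.

\begin{lemma}\label{lem:search}
Fix $\theta_0$ from a good round, and let $\Psi(t)$ be the probability, given $t$, that one lie succeeds. There is a nonempty set $H$, depending only on $g$ and $\theta_0$, such that
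\[
\P\big(g(t)\ne\tp_H(t),\ \ \Psi(t)<\eta^{24}/2\big)=O(\eta).
\]
\end{lemma}

\begin{proof}
Let $E_b$ be the operator that averages over $t_b$. Let $P_b$ be the operator that averages over $t_b$ given the bit $\one\{t_b\le\theta\}$. Put $T_b=\rho P_b+(1-\rho)E_b$ and $T=\prod_bT_b$. Let $T^{-b}$ and $E^{-b}$ be the products of the $T_a$ and of the $E_a$ over $a\ne b$. These operators are self-adjoint and preserve the Efron-Stein components. Each $T_b$ has norm at most $\rho$ on functions with mean zero in $t_b$.

Define
\[
p_b=\P(t_b\le\theta),\qquad\phi_b(t_{-b})=\P(g(t)=b\,|\,t_{-b},\,t_b\le\theta),\qquad\mu_b=\E\phi_b .
\]
Then $\sum_bp_b\mu_b\le1$. If $t_b\le\theta$, the lie elects $b$ with probability at least $\rho\,T^{-b}\phi_b$. Hence
\begin{equation}\label{eq:psi}
\Psi(t)\ge\rho\sum_b\one\{t_b\le\theta,\ t_b<t_{g(t)}\}\;T^{-b}\phi_b(t_{-b}).
\end{equation}
Let $\lambda=\eta^8$ and $H_0=\{b:\mu_b\ge\lambda\}$, so that $\sum_{b\in H_0}p_b\le1/\lambda$. Put
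\[
\ell=\sum_{b\notin H_0}p_b\mu_b=\P(g(t)\notin H_0,\ t_{g(t)}\le\theta).
\]

\medskip\noindent\emph{Case 1: $\ell\le\eta/2$.} We take $H=H_0$. Since the round is good,
\[
w(H)\,\theta_0\ge\P(g(t)\in H,\ t_{g(t)}\le\theta_0)\ge\eta/2 .
\]
So $H$ is nonempty, and $a=\tp_H(t)$ has $t_a\le\theta$ except with probability $e^{-1/(2\eta)}$.

The function $T^{-b}\phi_b$ has mean $\mu_b$ and variance at most $\rho^2$, and it is independent of $t_b$. By Chebyshev's inequality, the probability that some $b\in H$ has $t_b\le\theta$ and $T^{-b}\phi_b<\lambda/2$ is at most $4\rho^2/\lambda^3=4\eta^8$.

Exclude these two events and the event of probability $\ell$ above. Then $g(t)$ is not better than $a$. If $g(t)\ne a$, then \eqref{eq:psi} gives $\Psi(t)\ge\rho\lambda/2=\eta^{24}/2$.

\medskip\noindent\emph{Case 2: $\ell>\eta/2$.} We show that $\P(\Psi<\eta^{24}/2)=O(\eta)$, so that any $H$ will do. Since the round is good, it suffices to bound the probability of
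\[
L=\{t_{g(t)}>\theta_0,\ \Psi(t)<\eta^{24}/2\}.
\]
Put $I_b=\one\{t_b\le\theta_0\}$, $\Sigma=\sum_{b\notin H_0}I_b\mu_b$ and $u_b=(T^{-b}-E^{-b})\one_L$. By \eqref{eq:psi} and self-adjointness,
\begin{equation}\label{eq:light}
\frac{\eta^8}2\ge\sum_{b\notin H_0}\E\big[\one_LI_b\,T^{-b}\phi_b\big]=\E[\one_L\Sigma]+\sum_{b\notin H_0}\E[u_bI_b\phi_b].
\end{equation}
The exponential distribution function is concave, so $\E I_b\ge\eta^2p_b$. Thus $\E\Sigma\ge\eta^3/2$. Also $\Var\Sigma\le\sum_{b\notin H_0}p_b\mu_b^2\le\lambda$. Therefore $\E[\one_L\Sigma]\ge\P(L)\,\eta^3/2-\eta^4$.

To bound the last sum in \eqref{eq:light}, compare $u_b$ with $u=T\one_L-\P(L)$. Consider the Efron-Stein component of $\one_L$ indexed by $R$. It contributes nothing to $u_b-u$ if $b\notin R$. Its norm is multiplied by at most $\rho$ if $R=\{b\}$, and by at most $2\rho^{|R|-1}$ in the remaining cases. So $\sum_b\|u_b-u\|^2\le8\rho^2$. By Cauchy-Schwarz,
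\[
\sum_b\E\big[|u_b-u|\,I_b\phi_b\big]\le\sqrt8\,\rho\,\Big(\sum_bp_b\mu_b\Big)^{1/2}\le3\rho .
\]
The function $u$ depends on $t_b$ only through the bit $\one\{t_b\le\theta\}$. Hence
\[
\sum_b\E\big[|u|\,I_b\phi_b\big]\le\sum_b\E\big[|u|\,\one\{t_b\le\theta,\ g(t)=b\}\big]\le\|u\|\le\rho .
\]
Now \eqref{eq:light} gives $\P(L)\,\eta^3/2\le\eta^4+\eta^8/2+4\rho$. So $\P(L)=O(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:find}]
Draw in advance the auxiliary clocks $t''$ for all voters and all rounds. Given them and the other ballots, let $H_i$ be the set that Lemma~\ref{lem:search} provides for the first good round of voter $i$. If she has no good round, let $H_i=[q]$. For each value of the auxiliary clocks this is a system of menus. So Theorem~\ref{thm:menus} gives $\E\sqrt s\ge\sigma_0=c\eps^{4500}$.

A voter has no good round with probability at most $e^{-1/\eta}$. If $\Psi\ge\eta^{24}/2$ in her first good round, then her search fails with probability at most $e^{-1/(2\eta)}$. By Lemma~\ref{lem:search}, the probability that $W\ne W_i$ and the search of voter $i$ fails is therefore $O(\eta)$.

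Thus $s\le\tilde s+s'$ with $\E s'=O(n\eta)$, and
\[
\E\sqrt{\tilde s}\ge\sigma_0-O(\sqrt{n\eta}).
\]
Take $\eta$ to be a sufficiently small constant multiple of $\sigma_0^2/n$. Then $\E\sqrt{\tilde s}\ge\sigma_0/2$, and the number of evaluations is polynomial in $n/\eps$.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{itemize}
\item What is the least exponent $K$ for which \eqref{eq:main} holds with a constant independent of both $n$ and $q$? Our value is certainly wasteful.
\item Can $\TRIV$ be replaced by $\NONMANIP$ in Theorem~\ref{thm:PL}? By the proof of Proposition~\ref{prop:two}, this is a question about directed isoperimetry under arbitrary product measures.
\item Our argument uses the independence of the clocks within a ballot. Is there a bound free of $q$ for models that lack such a representation, such as the Mallows model?
\item Theorem~\ref{thm:find} uses a large polynomial number of evaluations. Can a voter succeed with probability $\mathrm{poly}(\eps)/n$, for every $q$, using a number of evaluations that depends only on $\eps$?
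\end{itemize}

\end{document}
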